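\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\usepackage{hyperref}

\newcommand{\A}{\mathbf{A}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\rH}{{\rm H}}
\newcommand{\Ga}{\mathbf{G}_{\rm a}}
\newcommand{\Gm}{\mathbf{G}_{\rm m}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Spec}{Spec}
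\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{MANIN'S CONJECTURE FOR COMMUTATIVE LINEAR ALGEBRAIC GROUPS OVER GLOBAL FUNCTION FIELDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and equidistribution, for every smooth projective equivariant compactification of a connected commutative linear algebraic group over a global function field. Nothing is assumed about the characteristic or the boundary, and resolution of singularities is not used. We also find the first pole of the height zeta function of every big line bundle, even when the compactification is only regular. In that case the answer is governed by the smooth locus.
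\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be a global function field of genus $g$ with constant field $\F_q$, and let $G$ be a connected commutative linear algebraic $k$-group of dimension $n>0$. An {\em equivariant compactification} of $G$ is an integral projective $k$-scheme $X$ which contains $G$ as a dense open subscheme, and to which the translation action of $G$ extends. An adelically metrized line bundle $L$ on $X$ has a height function $H_L$ and a height zeta function
\[
Z_L(s) := \sum_{x \in G(k)} H_L(x)^{-s}.
\]
The conjectures of Batyrev, Manin and Peyre \cite{bm,peyre} predict the position and the order of the first pole of $Z_L$ and, when $L$ is anticanonical, the leading coefficient.

Over number fields these predictions were confirmed for tori by Batyrev and Tschinkel \cite{bt} and for vector groups by Chambert-Loir and Tschinkel \cite{clt}. Manin's conjecture is now known there for all connected solvable groups \cite{ttt}. Over function fields less is known. Bourqui \cite{bourqui} treated the anticanonical height for tori. Alfaraj \cite{alfaraj} treated forms of $\Ga^n$ under several hypotheses: the geometrically reduced part of the boundary must have strict normal crossings, the other components must satisfy a list of local conditions, and the relevant characters must have no poles along them. The first hypothesis is needed there even for $\Ga^n$ itself, since it is removed in \cite{clt} by resolution of singularities. Moreover, over an imperfect field a commutative group need not be the product of a torus and a unipotent group, and a unipotent one need not be a form of $\Ga^n$.

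In this paper we settle the commutative case in general. To state the result, suppose that $X$ is smooth and that $H$ is an anticanonical height. For a lattice $M$ with a continuous action of $\Gamma := {\rm Gal}(k_s/k)$, let $L(s,M) = \prod_v L_v(s,M)$ be the Artin $L$-function, and put $\ell(M) := \lim_{s \to 1}(s-1)^{\rk M^{\Gamma}}L(s,M)$. The metric determines measures $\tau_{H,v}$ on $X(k_v)$, and Peyre's invariants are
\[
\alpha^*(X) := \int_{\Eff(X)^{\vee}} e^{-\langle \omega_X^{-1}, y\rangle}dy, \qquad \beta(X) := \#\rH^1(k, \Pic X_{k_s}),
\]
\[
\tau_H := q^{n(1-g)}\,\ell(\Pic X_{k_s})\prod_v L_v(1, \Pic X_{k_s})^{-1}\tau_{H,v}.
\]
Here $dy$ gives covolume one to the lattice dual to $\Pic(X)$.

\begin{theorem}
\label{main}
Let $X$ be a smooth equivariant compactification of $G$, let $H$ be an anticanonical height, and let $r := \rk \Pic(X)$. Then $\sum_{x \in G(k)} H(x)^{-s}$ converges for ${\rm Re}(s)>1$, continues meromorphically to a larger half-plane, and has a pole of order $r$ at $s=1$. For every locally constant function $f$ on $X(\A)$,
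\[
\lim_{s \to 1^+}(s-1)^r\sum_{x \in G(k)} f(x)H(x)^{-s} = \alpha^*(X)\,\beta(X)\int_{X(\A)^{\Br}} f\,d\tau_H.
\]
In particular, the Brauer--Manin set $X(\A)^{\Br}$ is the closure of $G(k)$.
\end{theorem}

The generic fiber of a fibration of smooth varieties in characteristic $p$ is regular, but often not smooth. Our second result allows such compactifications, as well as arbitrary big line bundles. Let $X$ be regular, let $Y \subset X$ be its smooth locus, and let $\Eff(Y) \subset \Pic(Y)_{\R}$ be the cone generated by the effective divisors. If $Y = G$, then $G(k)$ is finite (Lemma \ref{cone}). Otherwise, for $L$ big on $X$, we put
\[
a(L) := \min\{t \in \R \mid t[L|_Y] + [\omega_Y] \in \Eff(Y)\},
\]
and we let $b(L)$ be the codimension of the smallest face of $\Eff(Y)$ containing $a(L)[L|_Y] + [\omega_Y]$. For smooth $X$ these are the invariants of Batyrev and Manin.

\begin{theorem}
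\label{big}
Let $X$ be a regular equivariant compactification of $G$ with $Y \neq G$, and let $L$ be a big adelically metrized line bundle on $X$. Then $Z_L(s)$ converges for ${\rm Re}(s) > a(L)$, continues meromorphically to a larger half-plane, and has a pole of order exactly $b(L)$ at $s = a(L)$.
\end{theorem}

One cannot replace $Y$ by $X$ in the definition of these invariants; see Example \ref{surface}.

As in \cite{bt,clt,bourqui,alfaraj}, we expand $Z_L$ in characters of $G(\A)/G(k)$. The difference is that we never evaluate the local Fourier transforms. Up to an acceptable error, they only see those local points which cross the boundary of an integral model transversally at a general point. This condition makes sense even along geometrically non-reduced components, because the boundary is generically smooth over $\F_q$. On such points a character is the Frobenius trace of a rank one local system on a jet space, and the Lang--Weil estimates apply. To identify the leading constant we make the universal torsor into a group, by an argument of Gabber \cite[\S3]{rospic}, and then use Rosengarten's duality theorems \cite{rosduality} and his formula for Tamagawa numbers \cite{rostamagawa}. The last sentence of Theorem \ref{main} is a by-product; for the Brauer--Manin obstruction on commutative groups in general, see \cite{donlagic}.

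\medskip

\noindent {\bf Notation and Conventions.} Linear algebraic groups are smooth and affine. We write $p$ for the characteristic of $k$, $B$ for the smooth projective curve with function field $k$, and $\A$ for the adele ring. A place $v$ has ring of integers $\calO_v \subset k_v$ and residue field $\F_v$ of order $q_v = q^{\deg v}$. An adelic metric is a family of locally constant $v$-adic norms, almost all of which come from one integral model. Cohomology is fppf, and $\widehat{G}$ is the sheaf of homomorphisms $G \to \Gm$. An {\em automorphic character} is a continuous character of finite order of $G(\A)/G(k)$. We put $\N := \Z_{\geq 0}$, and for a vector $d = (d_\alpha)$ we write $|d| := \sum|d_\alpha|$ and $z^d := \prod z_\alpha^{d_\alpha}$. Implied constants never depend on $v$.

\section{Brauer classes along arcs}

In this section $W$ is a smooth integral $\F_q$-variety of dimension $n+1$, $D \subset W$ is a prime divisor, and $\sA \in \Br(\F_q(W))$. We may shrink $W$ around the generic point of $D$. So we assume that $W$ is affine, that $\sA \in \Br(W-D)$, and that $W$ has \'etale coordinates $\pi, y_1, \dots, y_n$ with $D = \dv(\pi)$.

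An {\em arc} over a finite extension $\kappa/\F_q$ is an $\F_q$-morphism $c: \Spec \kappa[[t]] \to W$ with $c^*\pi = t$. It is determined by its center in $D(\kappa)$ and by the coefficients $c_{ij}$ of $t^j$ in $c^*y_i$ for $j \geq 1$, and these may be chosen freely. Keeping only the $c_{ij}$ with $j \leq l$ gives the {\em $l$-jet} of $c$, which is a $\kappa$-point of $J_l := D \times \mathbb{A}^{nl}$. Let $\inv_c(\sA) \in \Q/\Z$ be the invariant of $c^*\sA \in \Br(\kappa((t)))$.

Part (ii) of the next proposition is an analogue of a theorem of Harari \cite[Th.\,2.1.1]{harari}. Its proof uses Kato's filtration by pole order \cite{kato}. For related results on the evaluation of wild Brauer classes, see \cite{bn,km}.

\begin{proposition}
\label{arcs}
\begin{itemize}
\item[(i)] After shrinking $W$, there are $l \geq 1$ and $\theta \in \rH^1(J_l, \Q/\Z)$ such that, for every $\kappa$ and every arc $c$ over $\kappa$, $\inv_c(\sA)$ is the value of $\theta$ on the Frobenius element of the $l$-jet of $c$.
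\item[(ii)] If $\theta = 0$, then $\sA$ is unramified along $D$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) We may treat the primary components of $\sA$ separately. If the order is prime to $p$, take for $\theta$ the pullback of the residue of $\sA$ in $\rH^1(D, \Q/\Z)$. This works because residues commute with transversal pullback \cite[\S3.7]{ctsk}.

If the order is a power of $p$, then by Albert's theorem \cite[\S9.1]{gs} $\sA$ is the class of a cyclic algebra $[a,b)$, where $a$ is a Witt vector of some length $m$. Shrink $W$ so that the components of $a$ are regular on $W-D$ and $b$ is a unit times a power of $\pi$. The Schmid--Witt formula \cite{witt} says that, up to a universal sign,
\[
\inv_c(\sA) = p^{-m}\Tr_{\kappa/\F_p}(u),
\]
where $u$ is a Witt vector of length $m$ over $\kappa$. The components of $u$ are universal polynomials in finitely many coefficients of the Laurent series $c^*a$ and $c^*b$, and in the inverse of the leading coefficient of $c^*b$. For large $l$ they are therefore regular functions on $J_l$. We take for $\theta$ the Artin--Schreier--Witt class of $u$.

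(ii) We know that $\inv_c(\sA) = 0$ for every arc. This property passes to multiples of $\sA$, and to \'etale neighborhoods of the generic point of $D$. Let $\calO$ be the strict henselization at that point and $F$ its fraction field. A bar will denote reduction modulo $\pi$.

We first show that $\sA_F = 0$. Suppose not. Since $\Br(F)$ is $p$-primary, we may assume that $\sA_F$ has order $p$. The rule $f\,dh/h \mapsto [f,h)$ defines a surjection $\Omega^1_F \to \Br(F)[p]$ which kills exact forms and all forms $(f^p-f)dh/h$ \cite[\S9.2]{gs}. Represent $\sA_F$ by
\[
\varpi = \pi^{-\nu}\Big(\sum_i a_i\,dy_i + b\,\frac{d\pi}{\pi}\Big), \qquad a_i, b \in \calO,
\]
with $\nu \geq 0$ minimal. Then $\nu>0$, because $[f,h) = 0$ for $f \in \calO$ by Hensel's Lemma. Any such representative descends to an \'etale neighborhood, on which we may assume that it represents $\sA$. The case $m=1$ of the Schmid--Witt formula then gives
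\begin{equation}
\label{tracezero}
\Tr_{\kappa/\F_p}\Res(c^*\varpi) = 0 \quad \mbox{for every arc } c.
\end{equation}

Fix a center $w \in D(\kappa)$, and give $c_{ij}$ weight $j$. Expanding $a_i$ and $b$ as power series at $w$, we see that $\Res(c^*\varpi)$ is a polynomial in the $c_{ij}$ whose monomials have weight at most $\nu$. Its part of weight $\nu$ is the coefficient of $t^\nu$ in
\[
\sum_i \overline{a}_i(y(t))\,t\,y_i'(t) + \overline{b}(y(t)), \qquad y_i(t) := c^*y_i.
\]
In particular, $c_{i\nu}$ occurs only in the term $(\nu\overline{a}_i + \partial_i\overline{b})(w)\,c_{i\nu}$. Put $\eta := \sum \overline{a}_i\,dy_i$. Since $w$ and $c_{i\nu}$ are arbitrary, (\ref{tracezero}) implies that
\[
\nu\eta + d\overline{b} = 0.
\]
If $p \nmid \nu$, then $\varpi + \nu^{-1}d(\pi^{-\nu}b)$ is a representative with smaller $\nu$, which is impossible.

So $p \mid \nu$ and $d\overline{b} = 0$. Thus $\overline{b} = \overline{f}^p$ for some $f \in \calO$. Subtracting $(\pi^{-\nu}f^p - \pi^{-\nu/p}f)d\pi/\pi$ from $\varpi$, we may assume that $\overline{b} = 0$. For $i \neq j$, the only monomial of $\Res(c^*\varpi)$ divisible by $c_{i,\nu-1}c_{j1}$ is now
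\[
\big(\partial_i\overline{a}_j + (\nu-1)\partial_j\overline{a}_i\big)(w)\,c_{i,\nu-1}c_{j1}.
\]
Taking the mixed second difference of (\ref{tracezero}) in these two variables shows that the coefficient vanishes. That is, $d\eta = 0$. By Cartier's theorem, $\eta = d\overline{f}_0 + \sum_{e>0} \overline{f}_e^{\,p}\,d\overline{h}_e/\overline{h}_e$ for some $f_e \in \calO$ and $h_e \in \calO^\times$. Then
\[
\varpi - d(\pi^{-\nu}f_0) - \sum_{e>0}(\pi^{-\nu}f_e^p - \pi^{-\nu/p}f_e)\frac{dh_e}{h_e}
\]
is a representative with smaller $\nu$. This contradiction proves that $\sA_F = 0$.

It follows that, over the fraction field of the henselization at the generic point of $D$, we have $\sA = \sA_0 + (\phi, \pi)$. Here $\sA_0$ is unramified, and $\phi$ is the unramified lift of a class $\overline{\phi} \in \rH^1(\F_q(D), \Q/\Z)$ \cite[\S\S1.4, 3.6]{ctsk}. Descend this equality to an \'etale neighborhood with trivial residue extension. Since $\Br(\kappa[[t]]) = 0$, the invariant of an arc is, up to sign, the value of $\overline{\phi}$ at its center. So $\overline{\phi} = 0$ by the Chebotarev Density Theorem. Unramifiedness may be checked after henselization, so we are done.
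\end{proof}

\section{Heights and Euler products}

In this section and the next, $X$ is a regular equivariant compactification of $G$ with smooth locus $Y$. Since $G$ is affine, $Y-G$ is a union of prime divisors $D_\alpha$ ($\alpha \in I$). Since $G$ is smooth and connected, $Y$ and the $D_\alpha$ are $G$-stable. By Rosenlicht's Unit Theorem we have an exact sequence
\begin{equation}
\label{picseq}
\widehat{G}(k) \xrightarrow{\dv} \Z^I \longrightarrow \Pic(Y) \longrightarrow \Pic(G) \longrightarrow 0.
\end{equation}
The group $\Pic(G)$ is torsion, by a norm argument and the finiteness of $\Pic(G_{\overline{k}})$. So the $D_\alpha$ span $\Pic(Y)_{\Q}$.

\begin{lemma}
\label{cone}
\begin{itemize}
\item[(i)] We have $X(k_v) = Y(k_v)$ for all $v$.
\item[(ii)] No nontrivial $\xi \in \widehat{G}(k)$ is regular on $Y$. In particular, $\dv$ is injective.
\item[(iii)] The cone $\Eff(Y)$ is generated by the $D_\alpha$ and contains no line. If $L$ is big on $X$, then $[L|_Y] = \sum \lambda_\alpha[D_\alpha]$ for some $\lambda \in \Q_{>0}^I$.
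\item[(iv)] If $Y = G$, then $G(k)$ is finite.
\end{itemize}
\end{lemma}

\begin{proof}
Since $k_v/k$ is separable, $X_{k_v}$ is regular, hence smooth at its rational points. This is (i). A function regular on $Y$ is therefore bounded on $G(k_v)$. A nontrivial character is unbounded already on the maximal split torus, so (ii) follows.

Suppose that $\Delta \in \Z^I$ is linearly equivalent to an effective divisor. Then $\rH^0(Y_{\overline{k}}, \calO(\Delta))$ is a nonzero translation-stable subspace of $\overline{k}[G]$, so it contains a character by the Lie--Kolchin Theorem. This character is defined over a finite extension $k'/k$, and its norm $\xi \in \widehat{G}(k)$ satisfies $[k':k]\Delta + \dv(\xi) \geq 0$. Hence the $D_\alpha$ generate $\Eff(Y)$, which contains no line by (ii). If $L$ is big, then a multiple of $[L|_Y]$ minus $\sum[D_\alpha]$ is effective. This proves (iii).

Finally, spread $X$ out to a regular projective scheme over a dense open subset of $B$, and let $\sY$ be its relative smooth locus. Sections of a regular scheme lie in the smooth locus \cite[\S3.1, Prop.\,2]{blr}, so
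\begin{equation}
\label{sections}
X(k_v) = \sY(\calO_v) \quad \mbox{for almost all } v.
\end{equation}
If $Y = G$, then (i) and (\ref{sections}) show that $G(\A)$ is compact, and (iv) follows.
\end{proof}

From now on we assume that $Y \neq G$. Fix a nonzero invariant $n$-form $\omega$ on $G$, and write $\dv(\omega) = -\sum\rho_\alpha D_\alpha$ on $Y$. Let $\sD_\alpha$ be the closure of $D_\alpha$ in $\sY$. Choose a finite set $S$ of places so large that, over $B-S$, the following hold:
\begin{itemize}
\item the equality (\ref{sections}) is valid;
\item $\sG := \sY - \bigcup\sD_\alpha$ is a smooth group scheme, which acts on $\sY$ and preserves each $\sD_\alpha$;
\item the divisors on $\sY$ of $\omega$ and of the elements of $\widehat{G}(k)$ have no vertical components.
\end{itemize}

For $x \in G(k_v)$ we define $n_v(x) \in \N^I$ by $\|1_{D_\alpha}(x)\|_v = q_v^{-n_{v,\alpha}(x)}$. For $v \notin S$ we use the metric on $\calO(D_\alpha)$ given by $\sD_\alpha$. For $v \in S$ we use any locally constant metric over the compact space $Y(k_v)$ for which the exponents lie in $\N$. The measure $\tau_v := q_v^{-\langle\rho, n_v\rangle}|\omega|_v$ is a finite measure on $X(k_v)$, and the boundary has measure zero. For $v \notin S$, each congruence class modulo $\mathfrak{m}_v^j$ in $\sY(\calO_v)$ has measure $q_v^{-nj}$.

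\begin{lemma}
\label{volumes}
\begin{itemize}
\item[(i)] There is $R \geq 1$ such that $\tau_v\{x : |n_v(x)| \geq j\} \ll q_v^{-j/R}$ for all $v$ and all $j \geq 1$.
\item[(ii)] For each $\alpha$, let $\sD_\alpha^\circ \subset \sD_\alpha$ be a dense open subset which is smooth over $\F_q$ and meets no other $\sD_\beta$. For $v \notin S$, let $\Pi_{\alpha,v}$ be the set of $x \in \sY(\calO_v)$ which reduce into $\sD_\alpha^\circ$ and have $n_{v,\alpha}(x) = 1$. Then the complement of $\sG(\calO_v) \cup \bigcup_\alpha\Pi_{\alpha,v}$ has measure $O(q_v^{-2})$, and
\[
\tau_v(\Pi_{\alpha,v}) = N_\alpha(v)q_v^{-1} + O(q_v^{-3/2}),
\]
where $N_\alpha(v)$ is the number of components of $(D_\alpha)_{k_s}$ fixed by a Frobenius element at $v$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Cover $Y$ by finitely many affine open sets $U$, each with an \'etale map $y: U \to \mathbb{A}^n$ and an equation $h$ for $\sum D_\alpha$. Since $h$ is algebraic over $k(y)$, it divides in $\calO(U)$ some nonzero polynomial $Q(y)$. For almost all $v$ these data spread out over $\calO_v$, and $Q$ is nonzero modulo $\mathfrak{m}_v$. On integral points, $y$ locally preserves measure and has fibers of bounded size. So Lemma \ref{sublevel} applies. At each remaining place we argue in the same way, after covering $Y(k_v)$ by finitely many compact open subsets of the $U(k_v)$ and rescaling.

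(ii) Almost all fibers of $\sD_\alpha - \sD_\alpha^\circ$ over $B$ have dimension at most $n-2$. So the points reducing into this set have measure $O(q_v^{-2})$. Now let $w \in \sD_\alpha^\circ$ be an $\F_v$-point of the fiber at $v$. The completed local ring of $\sY$ at $w$ is $\F_v[[t_v, u_1, \dots, u_n]]$, with $t_v$ a uniformizer of $\calO_v$. The equation of $\sD_\alpha$ has a nonzero linear part $e_0t_v + \sum e_iu_i$. A section $u_i = u_{i1}t_v + \cdots$ has $n_{v,\alpha} \geq 2$ exactly when $e_0 + \sum e_iu_{i1} = 0$. This happens on a proportion at most $q_v^{-1}$ of the residue class of $w$. The first assertion follows, and the second then follows from the Lang--Weil estimate for the fibers of $\sD_\alpha$.
\end{proof}

We next record the duality theorems that we need. They are \cite[Thms.\,1.2.3, 1.2.9, 1.2.10]{rosduality}; part (ii) is the Pontryagin dual of the exactness of $G(k)_{\rm pro} \to G(\A)_{\rm pro} \to \rH^2(k, \widehat{G})^*$.

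\begin{theorem}[Rosengarten]
\label{duality}
\begin{itemize}
\item[(i)] A class in $\rH^2(k_v, \widehat{G})$ which pairs trivially with $G(k_v)$ is zero.
\item[(ii)] The automorphic characters are precisely the maps $x \mapsto \exp(2\pi i\sum_v \inv_v(x_v \cup \gamma))$ with $\gamma \in \rH^2(k, \widehat{G})$.
\item[(iii)] The groups $\Sha^2(\widehat{G})$ and $\Sha^1(G)$ are finite of the same order.
\end{itemize}
\end{theorem}

Pairing $\gamma$ with the tautological point of $G(G)$ gives a class $\sA \in \Br(G)$ with $x_v^*\sA = x_v \cup \gamma$. We say that $\sA$ {\em represents} the corresponding character.

For $x \in G(\A)$, put $d(x) := \sum_v n_v(x)\deg v \in \N^I$. A {\em box} is a nonempty compact open set $\Omega = \prod\Omega_v \subset X(\A)$. Given a box, there is a compact open subgroup $K = \prod K_v \subset G(\A)$, with $K_v = \sG(\calO_v)$ for almost all $v$, which preserves $\Omega$ and every $n_v$. Indeed, because the $D_\alpha$ are $G$-stable, $n_v(x'x) - n_v(x)$ extends to a locally constant function on $G(k_v) \times X(k_v)$. It vanishes for $x' = 1$, and $X(k_v)$ is compact.

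For an automorphic character $\psi$ trivial on $K$, we define
\[
\Phi_\psi(z) := \sum_{x \in (G(\A) \cap \Omega)/K}\psi(x)q^{-\langle\rho, d(x)\rangle}z^{d(x)} =: \sum_{d \in \N^I}c_\psi(d)z^d.
\]
This is the product of the local factors
\[
\Phi_{\psi,v}(z) = \frac{1}{|\omega|_v(K_v)}\int_{\Omega_v}\psi_v(x)z^{n_v(x)\deg v}d\tau_v(x).
\]

\begin{proposition}
\label{euler}
There are $\delta>0$ and finite sets $Z_\alpha(\psi)$ of roots of unity, independent of $\Omega$, with the following properties.
\begin{itemize}
\item[(i)] For almost all $v$, and uniformly for $|z_\alpha| \leq q^\delta$,
\[
\Phi_{\psi,v}(z) = 1 + \sum_\alpha m_{\alpha,v}z_\alpha^{\deg v} + O(q_v^{-3/2}), \qquad m_{\alpha,v} = O(q_v^{-1}).
\]
If $\zeta \in Z_\alpha(\psi)$, then $m_{\alpha,v} = \zeta^{\deg v}N_\alpha(v)q_v^{-1} + O(q_v^{-3/2})$.
\item[(ii)] The series $\Phi_\psi$ converges absolutely for $|z_\alpha|<1$. Its product with $\prod_\alpha\prod_{\zeta \in Z_\alpha(\psi)}(1-\zeta z_\alpha)$ extends to a bounded holomorphic function on $|z_\alpha|<q^\delta$.
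\item[(iii)] Let $\sA$ represent $\psi$. If $1 \in Z_\alpha(\psi)$, then $\sA$ is unramified along $D_\alpha$. If $\psi_v = 1$ for almost all $v$, then $1 \in Z_\alpha(\psi)$ for every $\alpha$.
\end{itemize}
\end{proposition}

\begin{proof}
The scheme $\sY$ is smooth over $\F_q$. Apply Proposition \ref{arcs} to $\sA$ and to a small neighborhood $W_\alpha \subset \sY$ of the generic point of $\sD_\alpha$. We obtain $l$ and $\theta$, and we view $\theta$ as taking values in $\C^\times$. Take $\sD_\alpha^\circ := \sD_\alpha \cap W_\alpha$ in Lemma \ref{volumes}, and put
\[
m_{\alpha,v} := \int_{\Pi_{\alpha,v}}\psi_v\,d\tau_v, \qquad \delta := \frac{1}{8R}.
\]
By Lemma \ref{volumes}(i), every $\Phi_{\psi,v}$ converges absolutely for $|z_\alpha| \leq q^\delta$. For almost all $v$ we have $|\omega|_v(K_v) = 1 + O(q_v^{-1})$, and the complement of $K_v \cup \bigcup\Pi_{\alpha,v}$ contributes
\[
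\ll \sum_{j \geq 1}q_v^{\delta j}\min(q_v^{-2}, q_v^{-j/R}) \ll q_v^{-3/2},
\]
as one sees by splitting the sum at $j = 4R$. This is the first assertion of (i).

Let $J \subset J_l$ be the open set of jets of arcs which are unramified over $B$. It is nonempty because $W_\alpha \to B$ is smooth. For $x \in \Pi_{\alpha,v}$ we have $\calO_v = \F_v[[x^*\pi]]$, so $x$ is such an arc. Conversely, such an arc over $\F_v$, lying above $v$, identifies $\F_v[[t]]$ with $\calO_v$ and so gives a point of $\Pi_{\alpha,v}$. Two points are congruent modulo $\mathfrak{m}_v^{l+1}$ exactly when the two arcs have the same $l$-jet. Since $\dim J = n(l+1)$, we get
\begin{equation}
\label{jetsum}
m_{\alpha,v} = q_v^{-\dim J}\sum_{j \in J_v(\F_v)}\theta(j),
\end{equation}
where $J_v$ is the fiber of $J \to B$.

Let $Z_\alpha(\psi)$ be the set of $\zeta$ such that $\theta(j) = \zeta^e$ for all $e$ and all $j \in J(\F_{q^e})$. The second assertion of (i) is then immediate from (\ref{jetsum}) and Lemma \ref{volumes}(ii). Let $\F_{q^c}$ be the constant field of $J$. If $\theta$ is geometrically nontrivial, then $Z_\alpha(\psi)$ is empty. Otherwise it is a coset of the group of $c$th roots of unity. In both cases the Lang--Weil estimates, in the form of the Chebotarev Density Theorem, give
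\[
q^{-e\dim J}\sum_{j \in J(\F_{q^e})}\theta(j) = \sum_{\zeta \in Z_\alpha(\psi)}\zeta^e + O(q^{-e/2}).
\]
The points whose image in $B$ has degree less than $e$ contribute $O(q^{-e/2})$ to the left side. Therefore
\begin{equation}
\label{primesum}
e\sum_{\deg v = e}m_{\alpha,v} = \sum_{\zeta \in Z_\alpha(\psi)}\zeta^e + O(q^{-e/2}).
\end{equation}
So $\exp(\sum_v m_{\alpha,v}z_\alpha^{\deg v})\prod_\zeta(1-\zeta z_\alpha)$ is holomorphic for $|z_\alpha|<q^{1/2}$. On the other hand, by (i),
\[
\Phi_{\psi,v}(z)\exp\Big(-\sum_\alpha m_{\alpha,v}z_\alpha^{\deg v}\Big) = 1 + O(q_v^{-3/2}),
\]
and the product of these terms converges uniformly for $|z_\alpha| \leq q^\delta$. This proves (ii), the absolute convergence coming from (i) for the trivial character.

If $1 \in Z_\alpha(\psi)$, then $\theta$ is trivial on $J$, hence on the normal scheme $J_l$, and Proposition \ref{arcs}(ii) applies. If $\psi_v = 1$ for almost all $v$, then the left side of (\ref{primesum}) is $q^{-e\dim J}\#J(\F_{q^e}) + O(q^{-e/2})$. Its mean value over $e$ is $1$, which forces $1 \in Z_\alpha(\psi)$.
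\end{proof}

Let $m$ be a common multiple of the orders of the elements of the $Z_\alpha(\psi)$. By Cauchy's estimates,
\begin{equation}
\label{numerator}
\Phi_\psi(z) = \frac{\sum_{e \in \N^I}F_{\psi,e}z^e}{\prod_\alpha(1-z_\alpha^m)}, \qquad F_{\psi,e} \ll q^{-\delta|e|}.
\end{equation}
Thus $c_\psi(d)$ is the sum of the $F_{\psi,e}$ with $e \leq d$ and $e \equiv d \pmod m$. In particular, it is bounded. For a tuple $\zeta$ of roots of unity, put
\[
r_\psi(\zeta) := \lim_{t \to 1^-}(1-t)^{\#I}\Phi_\psi(t\zeta^{-1}).
\]
This vanishes unless $\zeta \in \prod_\alpha Z_\alpha(\psi)$. Fourier inversion on $(\Z/m\Z)^I$ gives
\begin{equation}
\label{coefficients}
c_\psi(d) = \sum_\zeta r_\psi(\zeta)\zeta^d + o(1) \qquad \mbox{as } \min_\alpha d_\alpha \to \infty.
\end{equation}

\section{The first pole}

In this section we prove Theorem \ref{big}. Put $V := \Hom(\widehat{G}(k), \Z)$. Let $\sigma: \Z^I \to V$ be the transpose of $\dv$, and let $\Lambda := \ker\sigma$. By Lemma \ref{cone}, the cone $C := \Lambda_{\R} \cap \R_{\geq 0}^I$ is dual to $\Eff(Y)$.

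Define $\deg: G(\A) \to V$ by $\deg(x)(\xi) := \sum_v v(\xi(x_v))\deg v$, and let $G(\A)^1$ be its kernel. The image of $\deg$ has finite index, and $G(\A)^1/G(k)$ is compact \cite[I.5, IV.1.3]{oesterle}.

The function $\sigma(d(x)) - \deg(x)$ extends to a locally constant function on $X(\A)$, which depends only on the components in $S$. Let $\Omega$ be a box on which it has the constant value $c \in V$, and choose $K$ as before. Put
\[
h := \#\big(G(\A)^1/G(k)K\big), \qquad w := \#(G(k) \cap K).
\]
The group $G(\A)/G(k)K$ is finitely generated. So we may extend each of the $h$ characters of $G(\A)^1/G(k)K$ to an automorphic character, extending $1$ by $1$. Let $\Psi$ be the set of these extensions, and choose $m$ to work in (\ref{numerator}) for all $\psi \in \Psi$.

\begin{lemma}
\label{count}
Let $N_\Omega(d)$ be the number of $x \in G(k) \cap \Omega$ with $d(x) = d$. Then $N_\Omega(d) = 0$ if $\sigma(d) \neq c$, and otherwise
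\[
N_\Omega(d) = \frac{w}{h}\,q^{\langle\rho,d\rangle}\sum_{\psi \in \Psi}c_\psi(d).
\]
\end{lemma}

\begin{proof}
A point $x \in G(\A) \cap \Omega$ lies in $G(\A)^1$ if and only if $\sigma(d(x)) = c$. For such $x$, the coset $xK$ contains $\frac{w}{h}\sum_{\psi}\psi(x)$ rational points.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{big}$]
Choose $\lambda$ as in Lemma \ref{cone}(iii), and write $a := a(L)$ and $b := b(L)$. On $G(k)$, the height $H_L$ is the product of $q^{\langle\lambda,d\rangle}$ and a positive locally constant function on $X(\A)$. Partition $X(\A)$ into finitely many boxes on which this function is constant as well. It is enough to prove the convergence, the continuation and the upper bound $O((s-a)^{-b})$ for each series
\[
Z_\Omega(s) := \sum_d N_\Omega(d)q^{-s\langle\lambda,d\rangle},
\]
and to prove the matching lower bound for one box of our choice.

Let $I'$ be the set of $\alpha$ such that $[D_\alpha]$ does not lie in the face which defines $b$. The class of $a\lambda-\rho$ lies in the relative interior of that face, so it equals $\sum_{\alpha \notin I'}\mu_\alpha[D_\alpha]$ with all $\mu_\alpha>0$. Hence
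\begin{equation}
\label{adjoint}
\langle a\lambda-\rho, d\rangle = \sum_{\alpha \notin I'}\mu_\alpha d_\alpha + \mbox{constant} \qquad \mbox{when } \sigma(d) = c.
\end{equation}
The lattice $\Lambda' := \Lambda \cap \Z^{I'}$ has rank $b \geq 1$. It contains a vector whose coordinates in $I'$ are all positive, namely a functional cutting out the face.

We begin with the upper bound. By Lemma \ref{count}, $N_\Omega(d) \ll q^{\langle\rho,d\rangle}$. Once the $d_\alpha$ with $\alpha \notin I'$ are fixed, $d$ ranges over part of a coset of $\Lambda'$. So (\ref{adjoint}) and the positivity of $\lambda$ show that $Z_\Omega(s)$ converges for ${\rm Re}(s)>a$, and that it is $O((s-a)^{-b})$ as $s \to a^+$.

Next we prove the continuation. Put $z_\alpha := q^{\rho_\alpha - s\lambda_\alpha}$. By Lemma \ref{count} and (\ref{numerator}),
\[
Z_\Omega(s) = \frac{w}{h}\sum_{\psi \in \Psi}\sum_{e \in \N^I}F_{\psi,e}\sum_{\substack{d' \in \N^I \\ m\sigma(d') = c - \sigma(e)}}z^{e+md'}.
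\]
Let $U \subset \Lambda$ be the set of primitive generators of the extremal rays of $C$. Multiply by $\prod_{u \in U}(1-z^{mu})$, which is a nonzero entire function of $s$. By Lemma \ref{lattice}, the innermost sum becomes a polynomial in $z$ of degree $O(1+|e|)$ with bounded coefficients. Each of its monomials $z^d$ has $\sigma(d) = c$. So by (\ref{adjoint}) we have $|z^d| \ll q^{\epsilon\langle\lambda,d\rangle}$ for ${\rm Re}(s)>a-\epsilon$. Since $F_{\psi,e} \ll q^{-\delta|e|}$, the sum over $e$ converges uniformly on this half-plane when $\epsilon>0$ is small.

Finally we prove the lower bound. Keep $K$, $\Psi$ and $m$ fixed. Let $S' \supset S$ be a large finite set of places, and take
\[
\Omega := \prod_{v \in S'}K_v \times \prod_{v \notin S'}X(k_v).
\]
With $d_0 := d(1)$, we then have $c = \sigma(d_0)$ and $\Phi_\psi(z) = q^{-\langle\rho,d_0\rangle}z^{d_0}\prod_{v \notin S'}\Phi_{\psi,v}(z)$. Let $\Phi'_\psi$ be obtained from the last product by setting $z_\alpha = 0$ for $\alpha \notin I'$. It has the shape (\ref{numerator}), with $I'$ in place of $I$. Define $r'_\psi(\zeta)$ accordingly. By (\ref{coefficients}), for $e \in m\Lambda'$ with $\min_{\alpha \in I'}e_\alpha \to \infty$,
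\begin{equation}
\label{lower}
q^{-\langle\rho,e\rangle}N_\Omega(d_0+e) \longrightarrow \frac{w}{h}\sum_{\psi \in \Psi}\ \sum_{\zeta \in \prod_{\alpha \in I'}Z_\alpha(\psi)}r'_\psi(\zeta).
\end{equation}
The set of pairs $(\psi,\zeta)$ here contains $(1,1)$ and does not depend on $S'$. For each pair, Proposition \ref{euler}(i) shows that the Euler factors of $\Phi'_\psi(t\zeta^{-1})$ are
\[
1 + \sum_{\alpha \in I'}N_\alpha(v)q_v^{-1}t^{\deg v} + O(q_v^{-3/2}), \qquad 0 \leq t \leq 1.
\]
Comparison with the product of the Dedekind zeta functions of the fields of definition of the components of the $(D_\alpha)_{k_s}$, one for each $\alpha \in I'$, gives $r'_1(1)>0$. The same formula shows that every ratio $r'_\psi(\zeta)/r'_1(1)$ tends to $1$ as $S'$ grows. So the limit in (\ref{lower}) is positive for large $S'$. Since $\langle a\lambda-\rho, e\rangle = 0$ for $e \in \Lambda'$, we conclude that
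\[
Z_\Omega(s) \gg \sum_e q^{-(s-a)\langle\lambda,e\rangle} \gg (s-a)^{-b} \qquad \mbox{as } s \to a^+,
\]
where $e$ runs over the elements of $m\Lambda'$ whose coordinates in $I'$ are all large.
\end{proof}

\section{The universal torsor as a group}

In this section and the next, $X$ is smooth. Since $G_{\overline{k}}$ is rational, $\rH^1(X, \calO_X) = 0$ \cite{cr} and $\Pic(X_{\overline{k}})$ is free of finite rank \cite[App.\,2.A]{cts}. In particular, $\Pic_{X/k}$ is \'etale. Let $T$ be the torus with character group $\Pic(X_{k_s})$, and let $P$ be the permutation lattice of divisors on $X_{k_s}$ supported in the boundary. There is a universal $T$-torsor $\sT \to X$ with a rational point above $1 \in G(k)$. Over any separably closed extension of $k$, it has trivial Picard group and only constant units \cite[Prop.\,2.1.1, \S2.2]{cts}.

The proof of the following proposition adapts Gabber's argument in \cite[Prop.\,3.1]{rospic}. The \'etaleness of the Picard scheme takes the place of the unirationality assumed there. As in that paper, $\Ext^1(G, \Gm)$ is regarded as a subgroup of $\Pic(G)$.

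\begin{proposition}
\label{theta}
We have $\Pic(G) = \Ext^1(G, \Gm)$. The torsor $E := \sT|_G$ has the structure of a connected commutative linear algebraic group, which is an extension of $G$ by $T$. If $k'$ is a separable closure of $k$ or of some $k_v$, then $\Pic(E_{k'}) = 0$ and $\widehat{E}(k') = P$.
\end{proposition}

\begin{proof}
For a $k$-algebra $A$, let $E'(A)$ be the group of pairs $(x, \phi)$, where $x \in G(A)$ and $\phi$ is a $T$-equivariant automorphism of $\sT_A$ covering translation by $x$. The kernel of $E' \to G$ is $T$, because $\rH^0(X_A, \calO) = A$. The connected group $G$ acts trivially on the \'etale scheme $\Pic_{X/k}$. So each translate of $\sT_A$ is isomorphic to $\sT_A$ fppf locally on $\Spec(A)$, and $E' \to G$ is surjective. Thus $E'$ is a $T$-torsor over $G$, hence a connected linear algebraic group. It is commutative, as is every extension of a smooth connected commutative group by a torus \cite[Lem.\,4.2]{rospic}. Acting on the chosen rational point of $\sT$ gives a map of $T$-torsors $E' \to E$, which must be an isomorphism.

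The same argument applies to any $\Gm$-torsor over $X$. Since $\Pic(X) \to \Pic(G)$ is surjective, this proves the first assertion. Finally, $E_{k'}$ is open in $\sT_{k'}$, and the group of divisors supported in its complement is $P$. So the last assertion follows from the properties of $\sT$ recalled above and Rosenlicht's Unit Theorem.
\end{proof}

Let $\Xi$ be the group of automorphic characters $\chi$ such that $\chi_v = 1$ for almost all $v$. For tori, the next result is a consequence of Voskresenskii's exact sequence; see \cite[\S9]{sansuc}.

\begin{proposition}
\label{beta}
The group $\Xi$ is finite, and $\#\Xi \cdot \#\Sha^1(G) = \beta(X)$.
\end{proposition}

\begin{proof}
Write $\Sha^2_\omega$ for the subgroup of $\rH^2(k, \cdot)$ consisting of the classes which vanish at almost all places. By Theorem \ref{duality}, $\Xi \simeq \Sha^2_\omega(\widehat{G})/\Sha^2(\widehat{G})$. So it suffices to show that $\Sha^2_\omega(\widehat{G}) \simeq \rH^1(k, \widehat{T})$.

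We use three facts from \cite[\S2.3, App.\,D]{rosduality}. The sequence $0 \to \widehat{G} \to \widehat{E} \to \widehat{T} \to 0$ is exact. Over any extension field, $\rH^1(\cdot, \widehat{E}) = \Ext^1(E, \Gm)$. The cohomology of $\widehat{E}$ commutes with filtered direct limits of rings.

By Proposition \ref{theta}, therefore, $\rH^1(k_s, \widehat{E}) = 0$. The Hochschild--Serre spectral sequence gives $\rH^1(k, \widehat{E}) = \rH^1(\Gamma, P) = 0$, as well as an exact sequence
\begin{equation}
\label{hs}
0 \longrightarrow \rH^2(\Gamma, P) \longrightarrow \rH^2(k, \widehat{E}) \longrightarrow \rH^2(k_s, \widehat{E}).
\end{equation}
There is a similar sequence over each $k_v$.

We claim that $\Sha^2_\omega(\widehat{E}) = 0$. A class $\gamma$ in this group dies over some $(k_v)_s$. This field is separable over $k_s$, so it is a filtered union of smooth $k_s$-algebras, and each of them has a $k_s$-point. Hence $\gamma$ dies over $k_s$. By (\ref{hs}) and its local analogues, $\gamma \in \Sha^2_\omega(P)$. This group vanishes by Shapiro's Lemma and the Chebotarev Density Theorem, which proves the claim.

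It follows that $\rH^1(k, \widehat{T}) \to \rH^2(k, \widehat{G})$ is injective, and that its image contains $\Sha^2_\omega(\widehat{G})$. For the reverse inclusion, spread $\sT$ out to a torsor under a torus over a proper model of $X$. By Lang's Theorem and Hensel's Lemma, $E(k_v) \to G(k_v)$ is surjective for almost all $v$. A class coming from $\rH^1(k, \widehat{T})$ dies in $\rH^2(k, \widehat{E})$, so for these $v$ it pairs trivially with $G(k_v)$. By Theorem \ref{duality}(i), it vanishes at $v$.
\end{proof}

\section{The leading constant}

In this section we prove Theorem \ref{main}. Write $M := \widehat{G}(k_s)$. The Tamagawa measure and the Tamagawa number of $G$ are \cite[Chap.\,I]{oesterle}
\[
\mu := q^{n(1-g)}\ell(M)^{-1}\prod_v L_v(1,M)|\omega|_v, \qquad \tau(G) := \frac{\mu(G(\A)^1/G(k))}{(\log q)^{\rk V}[V : \deg G(\A)]}.
\]
Rosengarten's formula \cite[Thm.\,1.1]{rostamagawa} states that $\tau(G) = \#\Ext^1(G, \Gm)/\#\Sha^1(G)$. Together with Propositions \ref{theta} and \ref{beta}, it gives
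\begin{equation}
\label{constant}
\frac{\#\Pic(G)\cdot\#\Xi}{\tau(G)} = \beta(X).
\end{equation}

Let $\tau_0$ be Peyre's measure for the anticanonical height $H_0 := q^{\langle\rho,d\rangle}$. Its local measures are the $\tau_v$. For an automorphic character $\chi$ trivial on $K$, we abbreviate $r_\chi(1)$ to $r(\chi)$.

\begin{lemma}
\label{residues}
\begin{itemize}
\item[(i)] If $r(\chi) \neq 0$, then $\chi \in \Xi$. Every $\chi \in \Xi$ is represented by a class in $\Br(X)$, and so extends to a locally constant function on $X(\A)$.
\item[(ii)] We have $r(1) = (\log q)^{\#I}\mu(K)^{-1}\tau_0(\Omega)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $r(\chi) \neq 0$ or $\chi \in \Xi$, then $1 \in Z_\alpha(\chi)$ for all $\alpha$. By Proposition \ref{euler}(iii) and purity for the Brauer group \cite{ces}, a class representing $\chi$ lies in $\Br(X)$. Such a class extends over a proper model, so it vanishes on $X(k_v)$ for almost all $v$.

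(ii) We have
\[
\mu(K)\Phi_1(q^{-\epsilon}, \dots, q^{-\epsilon}) = q^{n(1-g)}\ell(M)^{-1}\prod_v L_v(1,M)\int_{\Omega_v}q_v^{-\epsilon|n_v|}d\tau_v.
\]
For almost all $v$, the fiber of $\sG$ is the product of a unipotent group and a torus with rational character group $M_{\Q}$. So $L_v(1,M)|\omega|_v(K_v) = 1$. The trace of Frobenius on $P$ is $\sum_\alpha N_\alpha(v)$. By Proposition \ref{euler}(i), the factor at $v$ is therefore $L_v(1+\epsilon, P)(1 + O(q_v^{-3/2}))$, uniformly for $\epsilon \geq 0$. Multiplying by $\epsilon^{\#I}$ and letting $\epsilon \to 0$, we obtain
\[
\frac{\mu(K)r(1)}{(\log q)^{\#I}} = q^{n(1-g)}\frac{\ell(P)}{\ell(M)}\prod_v\frac{L_v(1,M)}{L_v(1,P)}\tau_v(\Omega_v).
\]
By (\ref{picseq}) over $k_s$, we have $P_{\Q} \simeq M_{\Q} \oplus \Pic(X_{k_s})_{\Q}$. So the right side is $\tau_0(\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
The section $\omega^{-1}$ of $\omega_X^{-1}$ is a wedge of vector fields coming from ${\rm Lie}(G)$. It vanishes at every geometric point of the boundary, because the orbit of such a point is not open. So $\rho_\alpha \geq 1$ for all $\alpha$. Hence $\omega_X^{-1}$ is big, with $a = 1$ and $b = r$, and the first assertion follows from Theorem \ref{big}.

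We have $H = uH_0$ and $\tau_H = u^{-1}\tau_0$ for a positive locally constant function $u$ on $X(\A)$. So we may assume that $H = H_0$. We may also assume that $f$ is the indicator function of a box $\Omega$ as in Lemma \ref{count}, that every $\chi \in \Xi$ is constant on $\Omega$, and that every $\chi \in \Xi$ is trivial on $K$. Then
\begin{equation}
\label{anticanonical}
Z_\Omega(1+\epsilon) = \frac{w}{h}\sum_{\psi \in \Psi}\ \sum_{d \in \N^I,\ \sigma(d) = c}c_\psi(d)q^{-\epsilon\langle\rho,d\rangle}.
\end{equation}

By (\ref{picseq}), $\Z^I/\widehat{G}(k)$ is a subgroup of index $\#\Pic(G)$ in the free group $\Pic(X)$. It follows that $\sigma$ is surjective, and that
\[
\int_C e^{-\langle\rho,y\rangle}dy = \#\Pic(G)\cdot\alpha^*(X)
\]
when $dy$ is normalized by $\Lambda$. No coordinate vanishes identically on $\Lambda$. So the terms of (\ref{anticanonical}) in which some $d_\alpha$ lies below a given bound contribute $O(\epsilon^{1-r})$. We may therefore replace $c_\psi(d)$ by the main term of (\ref{coefficients}), at the cost of an error $o(\epsilon^{-r})$.

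Now take Riemann sums over the cosets of $m\Lambda$. A tuple $\zeta$ contributes $o(\epsilon^{-r})$ unless $d \mapsto \zeta^d$ is trivial on $\Lambda$. In that case $\zeta^d = \eta(\sigma(d))$ for a unique character $\eta$ of $V$ of finite order, and
\[
\sum_{d \in \N^I,\ \sigma(d) = c}\zeta^dq^{-\epsilon\langle\rho,d\rangle} \sim \eta(c)\,\frac{\#\Pic(G)\,\alpha^*(X)}{(\epsilon\log q)^r}.
\]
Since $\sigma(d(x)) = \deg(x) + c$ on $\Omega$, we have $r_\psi(\zeta)\eta(c) = r(\chi)$, where $\chi := \psi\cdot(\eta\circ\deg)^{-1}$. Each automorphic character trivial on $K$ arises from exactly $[V : \deg G(\A)]$ pairs $(\psi, \eta)$. By Lemma \ref{residues}(i), we obtain
\[
\lim_{\epsilon \to 0^+}\epsilon^rZ_\Omega(1+\epsilon) = \frac{w}{h}\,[V : \deg G(\A)]\,\frac{\#\Pic(G)\,\alpha^*(X)}{(\log q)^r}\,r(1)\sum_{\chi \in \Xi}\chi(\Omega).
\]

Let $X(\A)^\Xi$ be the open and closed set on which all $\chi \in \Xi$ equal $1$. The last sum is $\#\Xi$ if $\Omega \subset X(\A)^\Xi$, and is zero otherwise. We also have $\#I - r = \rk V$ and $\mu(G(\A)^1/G(k)) = h\mu(K)/w$. So Lemma \ref{residues}(ii) and (\ref{constant}) turn the limit into
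\[
\frac{\#\Pic(G)\cdot\#\Xi}{\tau(G)}\,\alpha^*(X)\,\tau_0(\Omega \cap X(\A)^\Xi) = \alpha^*(X)\,\beta(X)\,\tau_0(\Omega \cap X(\A)^\Xi).
\]
Every box has positive measure, so $G(k)$ is dense in $X(\A)^\Xi$. On the other hand, $X(\A)^{\Br}$ is closed, contains $G(k)$, and lies in $X(\A)^\Xi$ by Lemma \ref{residues}(i). The two sets therefore coincide, and the proof is complete.
\end{proof}

\begin{remark}
Suppose that $H$ takes values in $q^{\Z}$, and let $N(j)$ be the number of $x \in G(k)$ of height $q^j$. The zeta function is then meromorphic in $q^{1-s}$ on a disc of radius greater than $1$. By the proof of Theorem \ref{big} its poles are roots of unity, and by positivity of the coefficients they have order at most $r$. So for any sufficiently divisible $m_0$,
\[
\frac{1}{m_0}\sum_{i=0}^{m_0-1}\frac{N(j+i)}{q^{j+i}} = \alpha^*(X)\beta(X)\tau_H(X(\A)^{\Br})\frac{(\log q)^r}{(r-1)!}\,j^{r-1} + O(j^{r-2}).
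\]
\end{remark}

\section{A regular surface}

We end by showing that the smooth locus is needed in Theorem \ref{big}.

\begin{example}
\label{surface}
Let $G = \Ga^2$ act on $\mathbf{P}^2$ by translations, and choose $t \in k - k^p$. Take affine coordinates $x, z$ in which the line at infinity is $z = 0$. Let $X_1$ be the blow-up of the closed point $z = x^p - t = 0$. Then $X_1$ is regular. Its only non-smooth point is the point $z = u = 0$ of the chart $x^p - t = zu$. Let $X$ be the blow-up of that point. Both centers are $G$-stable, so $X$ is a regular equivariant compactification of $G$.

The boundary consists of the strict transform $D_0$ of the line, the strict transform $D_1$ of the first exceptional curve, and the second exceptional curve $D_2$. Thus $\Pic(X)$ has rank $3$, and $\omega_X^{-1} = \calO(3D_0 + 2D_1 + D_2)$ is big. Both charts covering $D_2$ have the form $x^p - t = z^2u'$, with $D_2 = \{z = 0\}$. So $X$ is nowhere smooth along $D_2$, and $Y = X - D_2$. By Theorem \ref{big}, the anticanonical height zeta function has a pole of order $2$ at $s = 1$. The invariants of $X$ itself would predict order $3$.
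\end{example}

\appendix

\section{Two elementary estimates}

\begin{lemma}
\label{sublevel}
Let $Q \in \calO_v[y_1, \dots, y_n]$ be nonzero modulo $\mathfrak{m}_v$ and of degree at most $e$, where $e \geq 1$. For every real $j>0$, the set of $y \in \calO_v^n$ with $v(Q(y)) \geq j$ has measure at most $ne\,q_v^{-j/(ne)}$.
\end{lemma}

\begin{proof}
For $n = 1$, factor $Q$ over $\overline{k}_v$ as a unit times a product of primitive linear polynomials. If $v(Q(y)) \geq j$, then some factor has valuation at least $j/e$ at $y$. This confines $y$ to one of at most $e$ sets of diameter at most $q_v^{-j/e}$.

For $n>1$, regard $Q$ as a polynomial in $y_n$, and choose a coefficient $Q_0(y_1, \dots, y_{n-1})$ which is nonzero modulo $\mathfrak{m}_v$. By induction, the set where $v(Q_0) \geq j(n-1)/n$ has measure at most $(n-1)e\,q_v^{-j/(ne)}$. Outside this set, divide $Q$ by its content as a polynomial in $y_n$, and apply the case of one variable with $j/n$ in place of $j$.
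\end{proof}

\begin{lemma}
\label{lattice}
Let $\sigma: \Z^I \to V$ be a homomorphism of lattices, and fix a norm on $V_{\R}$. Let $U$ be the set of primitive generators of the extremal rays of $C := \ker(\sigma)_{\R} \cap \R_{\geq 0}^I$. For $c \in V$, the series
\[
\prod_{u \in U}(1-z^u)\sum_{d \in \N^I,\ \sigma(d) = c}z^d
\]
is a polynomial of degree $O(1+|c|)$ whose coefficients have absolute value at most $2^{\#U}$.
\end{lemma}

\begin{proof}
Only monomials $z^d$ with $d \in \N^I$ and $\sigma(d) = c$ occur. The coefficient of such a monomial is $\sum(-1)^{\#U'}$, taken over the subsets $U' \subset U$ with $\sum_{u \in U'}u \leq d$. Let $I_0$ be the set of $\alpha$ with $d_\alpha < \sum_{u \in U}u_\alpha$. The condition on $U'$ involves only the coordinates in $I_0$. So if some $u \in U$ vanishes on $I_0$, then the terms cancel in pairs.

Otherwise no nonzero element of $C$ vanishes on $I_0$, because the elements which do so form a face. By compactness of the standard simplex, we then have $|y| \ll |\sigma(y)| + \sum_{\alpha \in I_0}y_\alpha$ for all $y \in \R_{\geq 0}^I$. Taking $y = d$ gives $|d| \ll 1+|c|$.
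\end{proof}

\begin{thebibliography}{99}

\bibitem{alfaraj} A.~Alfaraj, {\em Manin's conjecture for equivariant compactifications of forms of $\mathbb{G}_a^n$}, arXiv:2505.04562.

\bibitem{bm} V.~Batyrev and Yu.~Manin, {\em Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. {\bf 286} (1990).

\bibitem{bt} V.~Batyrev and Yu.~Tschinkel, {\em Manin's conjecture for toric varieties}, J. Algebraic Geom. {\bf 7} (1998).

\bibitem{blr} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, {\em N\'eron Models}, Springer, 1990.

\bibitem{bourqui} D.~Bourqui, {\em Fonction z\^eta des hauteurs des vari\'et\'es toriques non d\'eploy\'ees}, Mem. Amer. Math. Soc. {\bf 211} (2011).

\bibitem{bn} M.~Bright and R.~Newton, {\em Evaluating the wild Brauer group}, Invent. Math. {\bf 234} (2023).

\bibitem{ces} K.~\v{C}esnavi\v{c}ius, {\em Purity for the Brauer group}, Duke Math. J. {\bf 168} (2019).

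\bibitem{clt} A.~Chambert-Loir and Yu.~Tschinkel, {\em On the distribution of points of bounded height on equivariant compactifications of vector groups}, Invent. Math. {\bf 148} (2002).

\bibitem{cr} A.~Chatzistamatiou and K.~R\"ulling, {\em Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory {\bf 5} (2011).

\bibitem{cts} J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc, {\em La descente sur les vari\'et\'es rationnelles, II}, Duke Math. J. {\bf 54} (1987).

\bibitem{ctsk} J.-L.~Colliot-Th\'el\`ene and A.~Skorobogatov, {\em The Brauer--Grothendieck Group}, Springer, 2021.

\bibitem{donlagic} A.~\DJ onlagi\'c, {\em Brauer--Manin obstructions for homogeneous spaces of commutative affine algebraic groups over global fields}, arXiv:2410.12127.

\bibitem{gs} P.~Gille and T.~Szamuely, {\em Central Simple Algebras and Galois Cohomology}, Cambridge University Press, 2006.

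\bibitem{harari} D.~Harari, {\em M\'ethode des fibrations et obstruction de Manin}, Duke Math. J. {\bf 75} (1994).

\bibitem{kato} K.~Kato, {\em Swan conductors for characters of degree one in the imperfect residue field case}, Contemp. Math. {\bf 83} (1989).

\bibitem{km} A.~Krishna and S.~Majumder, {\em The evaluation and Kato filtrations on the Brauer group in finite characteristic}, arXiv:2601.15461.

\bibitem{oesterle} J.~Oesterl\'e, {\em Nombres de Tamagawa et groupes unipotents en caract\'eristique $p$}, Invent. Math. {\bf 78} (1984).

\bibitem{peyre} E.~Peyre, {\em Points de hauteur born\'ee sur les vari\'et\'es de drapeaux en caract\'eristique finie}, Acta Arith. {\bf 152} (2012).

\bibitem{rospic} Z.~Rosengarten, {\em Translation-invariant line bundles on linear algebraic groups}, J. Algebraic Geom. {\bf 30} (2021).

\bibitem{rostamagawa} Z.~Rosengarten, {\em Tamagawa numbers and other invariants of pseudo-reductive groups over global function fields}, Algebra Number Theory {\bf 15} (2021).

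\bibitem{rosduality} Z.~Rosengarten, {\em Tate duality in positive dimension over function fields}, Mem. Amer. Math. Soc. {\bf 290} (2023). Numbering as in arXiv:1805.00522.

\bibitem{sansuc} J.-J.~Sansuc, {\em Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. reine angew. Math. {\bf 327} (1981).

\bibitem{ttt} R.~Takloo-Bighash, S.~Tanimoto and Yu.~Tschinkel, {\em Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, arXiv:2612.37749.

\bibitem{witt} E.~Witt, {\em Zyklische K\"orper und Algebren der Charakteristik $p$ vom Grad $p^n$}, J. reine angew. Math. {\bf 176} (1937).

\end{thebibliography}

\end{document}
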